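\documentclass[10pt]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[round]{natbib}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\En}{\mathcal{E}}
\newcommand{\Al}{\mathcal{A}}
\newcommand{\ket}[1]{|#1\rangle}

\title{The quantum query complexity of graph isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of quantum queries to two adjacency matrices needed to decide whether two graphs on $n$ vertices are isomorphic, when neither graph is known in advance and no promise is made about them. We give an algorithm that makes $n^{3/2}(\log n)^{O(1)}$ queries. This matches the known lower bound up to the logarithmic factor; to our knowledge, no subquadratic algorithm was previously available. More generally, for every group $G$ of permutations of $N$ coordinates, isomorphism of two unknown strings under $G$ can be decided, and an isomorphism found, with $\sqrt{N(1+\log|G|)}\,(\log N)^{O(1)}$ queries. The analysis rests on a two-sample inequality for random permutations that holds uniformly over all subsets of the coordinates and has no additive error term.
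\end{abstract}

\section{Introduction}
\label{sec:intro}
The string isomorphism problem for a group $G$ of permutations of an $N$-element set $\Omega$ is specified by
\begin{equation*}
x,y\in\{0,1\}^{\Omega};\qquad \text{\textsc{yes}}\colon gy=x\text{ for some }g\in G,\qquad \text{\textsc{no}}\colon gy\neq x\text{ for all }g\in G.
\end{equation*}
Graph isomorphism is the case in which $\Omega$ consists of the pairs from a set of $n$ vertices and $G$ is the symmetric group acting on these pairs. The algorithms of \citet{luks} and \citet{babai} are formulated in this generality. A classical algorithm must inspect a constant fraction of the input, since it must distinguish the zero string from a string with a single one.

Quantum algorithms are known to do better when one of the two strings is fixed in advance. There are then at most $|G|$ positive inputs, and \citet{ambainis09} used this to show that isomorphism to a fixed graph can be decided with $O(n^{3/2})$ queries. They also observed that the lower bound of \citet{durr} for connectivity makes this optimal. When {\em both} graphs are unknown, the lower bound persists, but we are aware of no upper bound below the trivial $O(n^2)$.

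We close this gap up to a logarithmic factor. Theorem~\ref{thm:main} shows that, for every $G$, two unknown strings can be compared with
\begin{equation*}
O\Bigl(\sqrt{N(1+\log|G|)}\,\log^{24}N\Bigr)
\end{equation*}
quantum queries. Consequently, up to logarithmic factors, the quantum query complexity of graph isomorphism is $n^{3/2}$, and that of $k$-uniform hypergraph isomorphism is $n^{(k+1)/2}$.

The second unknown string changes the problem considerably. The number of positive inputs rises to at least $2^N$, so the input can no longer be identified by eliminating candidates. For special groups there are other methods; cyclic shifts, for instance, are handled by quantum string matching \citep{ramesh}. For general groups, earlier work assumes that in the negative case every $g$ fails on an $\epsilon$ fraction of the coordinates. Under this promise, \citet{cfmw} test graph isomorphism with $n^{7/6}(\log n)^{O(1)}$ queries for constant $\epsilon$, and \citet{hlm} test isomorphism under any $G$ with $O(\epsilon^{-1}\log|G|)$ queries. Recently, \citet{kulkarni} proposed an algorithm with $O(\epsilon^{-1}n^{3/2}\log n)$ queries for a gapped problem on correlated Erd\H{o}s--R\'enyi graphs. Exact isomorphism corresponds to $\epsilon=1/N$, where none of these results improves on reading the input. The hidden subgroup algorithm of \citet{ehk} needs no gap, but each call to its oracle returns an entire relabeled graph.

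The work closest to ours is that of \citet{hlm}. Like them, we examine all permutations at once by a joint measurement on about $\log|G|$ copies of a state. Our state, however, encodes only the differences of the input along the edges of an auxiliary graph, which is built from approximate isomorphisms found earlier. Few of these differences are nonzero, so the state is sensitive to a small number of mismatches and yields better approximate isomorphisms. The difficulty is that the earlier approximations may be unrelated to any true isomorphism, and passing to differences might then discard the information needed to find one. Our main technical contribution, Lemma~\ref{lem:two}, shows that this does not happen, whatever procedure produced the approximations, provided that its inputs were randomly relabeled.

All of our results concern queries. The operations performed between queries are not efficient, and we make no claim about running time.

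Section~\ref{sec:setting} describes the model and states the published results that we use. Section~\ref{sec:main} presents three lemmas and derives the algorithm from them. Section~\ref{sec:examples} treats graphs, hypergraphs and other examples, together with matching lower bounds. Section~\ref{sec:ext} covers larger alphabets, automorphisms and property testing, and Section~\ref{sec:discussion} lists remaining questions. The three lemmas are proved in the appendix.

\section{Background and Setting}
\label{sec:setting}
A permutation $g$ of $\Omega$ acts on strings by $(gy)(u)=y(g^{-1}u)$. We write $|x-y|$ for Hamming distance, so that
\begin{equation*}
|gy-x|=\#\{u\in\Omega\colon y(u)\neq x(gu)\}.
\end{equation*}
The group $G$ is known to the algorithm, and we put $L=1+\ln|G|$. The symbols $C,C_0,C_1$ denote absolute constants; the value of $C$ may change from line to line.

\begin{definition}
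Let $\Omega'=\{u'\colon u\in\Omega\}$ be a disjoint copy of $\Omega$. We regard the input as a single string $z=(x,y)$ on $\Omega\cup\Omega'$, with $z(u)=x(u)$ and $z(u')=y(u)$. A {\em query} is the unitary map $\ket{v,b}\mapsto\ket{v,b\oplus z(v)}$. An algorithm may interleave queries with arbitrary quantum operations that do not depend on $z$. The {\em quantum query complexity} of a problem is the least worst-case number of queries among algorithms that err with probability at most $1/3$ on every input.
\end{definition}

\begin{definition}
The {\em energy} of $f\in\mathbb{R}^V$ on a multigraph $\Gamma=(V,E)$ is
\begin{equation*}
\En_\Gamma(f)=\sum_{\{u,v\}\in E}(f(u)-f(v))^2 .
\end{equation*}
For nonnegative weights $\omega$ on the unordered pairs from $V$, we likewise put $\En_\omega(f)=\sum_{\{u,v\}}\omega(u,v)(f(u)-f(v))^2$, and we write $|\omega|$ for the total weight. A multigraph $\Delta$ on $V$ is {\em $\kappa$-dominated} by $\Gamma$ if $\En_\Delta(f)\leq\kappa\,\En_\Gamma(f)$ for all $f\in\{0,1\}^V$.
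\end{definition}

\begin{remark}
For Boolean $f$, the energy counts the edges {\em cut} by $f$, that is, those whose ends receive different values. Domination is thus a statement about cuts, and it need not extend to real $f$. A path with $k$ edges $1$-dominates a single edge joining its ends, whereas the best constant for real $f$ is $k$.
\end{remark}

\subsection{Aligners and random relabeling}
An {\em aligner} is a quantum algorithm $\Al$ that, on every input $(x,y)$, returns an element $\Al(x,y)$ of $G$. It has {\em accuracy $d$ with failure probability $p$} if, for every isomorphic pair $(x,y)$, its output $g$ satisfies $|gy-x|\leq d$ with probability at least $1-p$. Its {\em symmetrization} is the aligner
\begin{equation*}
\Al^\circ(x,y)=\Al(x,\gamma y)\,\gamma,\qquad \gamma\text{ uniform on }G .
\end{equation*}
This is the random relabeling familiar from \citet{gmw}. It preserves the number of queries, the accuracy and the failure probability. If $\pi\in G$ and $\pi y=x$, then $\Al^\circ(x,y)\pi^{-1}=\Al(x,\gamma\pi^{-1}x)\,\gamma\pi^{-1}$, and $\gamma\pi^{-1}$ is again uniform on $G$. Hence
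\begin{equation}
\label{eq:law}
\Al^\circ(x,y)\,\pi^{-1}\ \overset{d}{=}\ \Al^\circ(x,x).
\end{equation}
This identity is exact and requires no assumption on the accuracy of $\Al$.

\subsection{Search, flows and matrix concentration}
We use three known results. The first collects standard forms of quantum search and counting \citep{bbht,bhmt}.

\begin{theorem}
\label{thm:search}
Let $r\geq1$. Each of the following can be done with failure probability at most $2^{-r}$. The query bounds hold on all inputs, whether or not the stated assumptions are met.
\begin{enumerate}
\item[(i)] Suppose that a unitary circuit with $O(1)$ queries prepares a state whose flagged component has squared norm at least $p$. With $O(r/\sqrt p)$ queries one can produce exactly the normalized flagged component, any failure being announced.
\item[(ii)] Suppose that each of $M$ items can be checked for a mark with $O(1)$ queries, and let $0<k\leq M$. With $O(r\sqrt{M/k})$ queries one can distinguish at most $k/2$ marked items from more than $k$.
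\item[(iii)] If at most $k$ of these $M$ items are marked, where $k\geq1$, then one can list the marked items with $O(r\sqrt{Mk})$ queries.
\end{enumerate}
\end{theorem}

The second is the approximate max-flow min-cut theorem of \citet{llr} and \citet{ar}.

\begin{theorem}
\label{thm:flow}
Let $\Gamma$ and $\Delta$ be loopless multigraphs on $V$, with $\Delta$ $\kappa$-dominated by $\Gamma$. Then each edge of $\Delta$ can be assigned a random simple path in $\Gamma$ joining its ends, in such a way that the expected number of paths through any one edge of $\Gamma$ is at most $C\kappa\log|V|$.
\end{theorem}

The third is a special case of \citet[Theorem~1.5]{tropp}. The norm of a matrix is its spectral norm.

\begin{theorem}
\label{thm:tropp}
Let $B_1,\dots,B_m$ be fixed $k\times k$ matrices with $\sum_i\|B_i\|^2\leq\sigma^2$, and let $\xi_1,\dots,\xi_m$ be independent uniform signs. Then $\mathbb{P}[\|\sum_i\xi_iB_i\|\geq\delta]\leq2k\exp(-\delta^2/(2\sigma^2))$ for every $\delta>0$.
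\end{theorem}

\section{Main Results}
\label{sec:main}
We may assume that $N$ exceeds a suitable absolute constant, since otherwise the whole input can be read. We fix
\begin{equation*}
\ell=\lceil\log_2N\rceil+1,\qquad m=\ell^7,\qquad F=(4m)^2 .
\end{equation*}
In particular, $\log_2(8emN)\leq2\ell$. A probability is called {\em negligible} if it is bounded by a function of $N$ alone that decays faster than every power of $N$. Theorem~\ref{thm:search} is always applied with $r=\ell^2$.

\subsection{Three technical lemmas}
The first lemma compares two samples from the same distribution on permutations. If the first sample nearly fixes a string $t$, and the second nearly carries a string $s$ to $t$, then $s$ must be close to $t$.

\begin{lemma}
\label{lem:two}
Let $a_1,\dots,a_m,b_1,\dots,b_m$ be independent random permutations of $\Omega$ with a common, arbitrary distribution. With probability at least $1-2\ell N\exp(-\ell^2/4096)$, the inequality
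\begin{equation}
\label{eq:two}
|s-t|\leq\frac{4\ell^2}{m}\sum_{i=1}^m\bigl(|a_it-t|+|b_is-t|\bigr)
\end{equation}
holds simultaneously for all $s,t\in\{0,1\}^\Omega$.
\end{lemma}

There are $4^N$ pairs $(s,t)$ and only polylogarithmically many samples, so a union bound is not available. A direct use of Theorem~\ref{thm:tropp} gives a uniform bound, but with an additive error of order $N\ell/m$. We need \eqref{eq:two} when its right side is far smaller than this.

In outline, the proof assigns each coordinate one of $\ell$ levels, by applying expander decomposition to the first-return maps of the sampled permutations on shrinking subsets of $\Omega$. At each level, matrix concentration is needed only for the deviation of $t$ from a function that is constant on each expander, and this removes the additive error. We then follow a cycle of $b_i$ from one coordinate at which $s$ and $t$ differ to the next. Apart from exceptions that can be counted, the level strictly decreases, which can happen only $\ell-1$ times in a row.

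Quantum measurements detect Euclidean distance, so we need energy inequalities for real functions. The second lemma supplies a single weighted graph that converts every domination by $\Gamma$ into such an inequality, without greatly enlarging any cut.

\begin{lemma}
\label{lem:short}
Let $\Gamma$ be a loopless multigraph on a set $V$ of $2N$ vertices, with at least one and at most $2mN$ edges. There are weights $\omega$, depending only on $\Gamma$, such that
\begin{enumerate}
\item[(a)] $|\omega|\leq6mN$;
\item[(b)] $\En_\omega(f)\leq32\ell^2\,\En_\Gamma(f)$ for all $f\in\{0,1\}^V$;
\item[(c)] if $\Delta$ is $\kappa$-dominated by $\Gamma$, then $\En_\Delta(f)\leq C_0\kappa\ell^2\,\En_\omega(f)$ for all $f\in\mathbb{R}^V$.
\end{enumerate}
\end{lemma}

The construction comes from the literature on flows. It uses an expander hierarchy \citep{racke,pt,grst} and places shortcuts on each expander, in the manner of \citet{haeupler} and \citet{bernstein}. We prove the form that we need in the appendix.

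The third lemma selects a subspace that nearly contains an unknown state.

\begin{lemma}
\label{lem:select}
Let $\{\Pi_g\}_{g\in\mathcal{G}}$ be a finite nonempty family of orthogonal projections on a finite-dimensional Hilbert space, and let $T\geq1$ be an integer. There is a measurement on $T$ copies of the space, with outcome $\hat g\in\mathcal{G}$, with the following property. If $\psi$ is a unit vector and $\Pi_g\psi=\psi$ for some $g\in\mathcal{G}$, then on input $\psi^{\otimes T}$,
\begin{equation*}
\mathbb{E}\,\|\psi-\Pi_{\hat g}\psi\|^2\leq\frac{2\ln|\mathcal{G}|}{T}.
\end{equation*}
\end{lemma}

This is a search counterpart of the test of \citet{hlm}. What matters for us is the linear dependence on $\log|\mathcal{G}|$, for which we claim no novelty: at the price of further logarithmic factors, the shadow tomography protocol of \citet{copw} could be used in its place. The appendix gives a short direct proof, using the measurement of \citet{bt} and a matrix version of the potential of \citet{lw}.

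\subsection{Approximate isomorphisms}
\label{sec:approx}
Let $V=\Omega\cup\Omega'$. For $g\in G$, let $\Delta_g$ be the perfect matching on $V$ with edges $\{u',gu\}$, $u\in\Omega$. Write a Boolean function on $V$ as $f=(t,s)$, where $t$ is its restriction to $\Omega$ and $s(u)=f(u')$. Then $\En_{\Delta_g}(f)=|gs-t|$, and in particular $\En_{\Delta_g}(z)=|gy-x|$.

\begin{definition}
Given an aligner $\Al$, make $m$ runs of $\Al^\circ(x,x)$, with outputs $a_1,\dots,a_m$, and $m$ runs of $\Al^\circ(x,y)$, with outputs $c_1,\dots,c_m$, all independently. The {\em comparison graph} $\Gamma$ on $V$ has the edges $\{u,a_iu\}$ and $\{u',c_iu\}$ for $u\in\Omega$ and $i\leq m$, with loops deleted. An element $g\in G$ is {\em admissible} if $\Delta_g$ is $(4\ell^2/m)$-dominated by $\Gamma$.
\end{definition}

Once the $2m$ runs are complete, both $\Gamma$ and the set of admissible elements are known without further queries.

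\begin{proposition}
\label{prop:comparison}
Let $\Al$ have accuracy $d$ with failure probability $p$, and suppose that $\pi y=x$ for a fixed $\pi\in G$. Except with probability $2mp$ plus a negligible term, $\pi$ is admissible and $\En_\Gamma(z)\leq2md$.
\end{proposition}

\begin{proof}
For Boolean $f=(t,s)$ we have
\begin{equation*}
\En_\Gamma(f)=\sum_{i=1}^m\bigl(|a_it-t|+|c_is-t|\bigr).
\end{equation*}
Taking $f=z$ gives $\En_\Gamma(z)\leq2md$ unless one of the runs fails. Next put $b_i=c_i\pi^{-1}$. By \eqref{eq:law}, the permutations $a_1,\dots,a_m,b_1,\dots,b_m$ are independent and identically distributed. On the event of Lemma~\ref{lem:two}, we may apply \eqref{eq:two} to the pair $(\pi s,t)$. Since $b_i\pi s=c_is$, this gives $\En_{\Delta_\pi}(f)\leq(4\ell^2/m)\,\En_\Gamma(f)$ for every Boolean $f$.
\end{proof}

The next theorem improves the accuracy by the factor $F$ using $2m$ recursive calls. The cost of a stage grows as the inverse square root of its accuracy. Since $\sqrt F=4m$, the last stage accounts for a constant fraction of the total bound.

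\begin{theorem}
\label{thm:align}
Put $d_j=N/F^j$. For every integer $j\geq0$ with $d_j\geq1/N$, there is an aligner $\Al_j$ that has accuracy $d_j$ with negligible failure probability and makes at most $C\ell^{17}L\sqrt{N/d_j}$ queries on every input.
\end{theorem}

\begin{proof}
The aligner $\Al_0$ returns the identity. We construct $\Al_{j+1}$ from $\Al_j$, writing $d=d_j$. If any step below cannot be completed, $\Al_{j+1}$ returns the identity.

First form the comparison graph $\Gamma$ of $\Al_j$. Let $\mathcal{G}$ be the set of admissible elements, let $\omega$ be given by Lemma~\ref{lem:short}, and put $q=64\ell^2md$. For the analysis, suppose that $\pi y=x$, and condition on a comparison graph for which the conclusions of Proposition~\ref{prop:comparison} hold. Then
\begin{equation}
\label{eq:good}
\pi\in\mathcal{G},\qquad\En_\omega(z)\leq q .
\end{equation}

We now define the state to be measured. Order $V$ arbitrarily, and consider the Hilbert space with orthonormal basis $\ket{\star}$ and $\ket{u,v}$, $u<v$. Put
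\begin{equation*}
\nabla f=\sum_{u<v}\sqrt{\omega(u,v)}\,\bigl(f(u)-f(v)\bigr)\ket{u,v},\qquad
\psi=\frac{\sqrt q\,\ket{\star}+\nabla z}{\sqrt{q+\En_\omega(z)}} .
\end{equation*}
Since $\|\nabla f\|^2=\En_\omega(f)$, the vector $\psi$ has norm one. To prepare it, start from the known state
\begin{equation*}
\frac{1}{\sqrt{q+|\omega|}}\Bigl(\sqrt q\,\ket{\star}+\sum_{u<v}\sqrt{\omega(u,v)}\,\ket{u,v}\Bigr).
\end{equation*}
Flag $\ket{\star}$, flag $\ket{u,v}$ if $z(u)\neq z(v)$, and reverse the sign of $\ket{u,v}$ if $z(u)<z(v)$. This takes four queries, including those that erase the values read. The flagged component is a multiple of $\psi$. By Lemma~\ref{lem:short}(a), its squared norm is at least $q/(q+|\omega|)\geq d/(2N)$. Theorem~\ref{thm:search}(i) therefore produces an exact copy of $\psi$ with $O(\ell^2\sqrt{N/d})$ queries.

For $g\in\mathcal{G}$, let $\Pi_g$ be the orthogonal projection onto the span of $\ket{\star}$ and the vectors $\nabla f$ with $f\in\mathbb{R}^V$ and $\En_{\Delta_g}(f)=0$. These projections are determined by $\Gamma$. We have $\Pi_\pi\psi=\psi$, because $\En_{\Delta_\pi}(z)=0$. If $g\in\mathcal{G}$ and $\En_{\Delta_g}(f)=0$, then $f$ is constant on each edge of $\Delta_g$, and Lemma~\ref{lem:short}(c) gives
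\begin{equation*}
|gy-x|=\En_{\Delta_g}(z-f)\leq\frac{4C_0\ell^4}{m}\,\|\nabla z-\nabla f\|^2 .
\end{equation*}
The minimum of $\|\nabla z-\nabla f\|^2$ over all such $f$ equals $(q+\En_\omega(z))\,\|\psi-\Pi_g\psi\|^2$. By \eqref{eq:good}, with $C_1=512C_0$,
\begin{equation}
\label{eq:sound}
|gy-x|\leq C_1\ell^6d\,\|\psi-\Pi_g\psi\|^2\qquad\text{for all }g\in\mathcal{G}.
\end{equation}

Apply Lemma~\ref{lem:select} with $T=\lceil16C_1\ell^6FL\rceil=O(\ell^{20}L)$. By \eqref{eq:sound}, its outcome satisfies $\mathbb{E}|\hat gy-x|\leq d/(8F)$, so $|\hat gy-x|\leq d/(2F)$ with probability at least $3/4$. Repeat this $\ell^2$ times on fresh copies. For each outcome, apply Theorem~\ref{thm:search}(ii) with $k=d/F$ to the mismatches of $\hat gy$ and $x$, and return the first outcome reported to have few mismatches. Except with negligible probability, some outcome is returned and it has at most $d/F=d_{j+1}$ mismatches. Here we have used that the number of copies of $\psi$ is polynomial in $N$, as $L\leq1+N\ln N$.

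It remains to solve the recursions for the failure probability $p_j$ and the number of queries $Q_j$. We have $p_0=Q_0=0$. The copies of $\psi$ cost $O(\ell^{24}L\sqrt{N/d})$ queries in all, and the counting costs $O(\ell^4\sqrt{NF/d})$, which is smaller. Since $\sqrt{N/d_j}=(4m)^j$,
\begin{equation*}
p_{j+1}\leq2m\,p_j+\beta,\qquad Q_{j+1}\leq2m\,Q_j+C\ell^{24}L\,(4m)^j,
\end{equation*}
where $\beta$ is negligible and does not depend on $j$. When $d_j\geq1/N$, the first recursion gives $p_j\leq(2m)^j\beta\leq N\beta$. The second gives
\begin{equation*}
Q_j\leq C\ell^{24}L\sum_{i=0}^{j-1}(2m)^{j-1-i}(4m)^i\leq2C\ell^{24}L\,(4m)^{j-1}=\tfrac12C\ell^{17}L\sqrt{N/d_j}.\qedhere
\end{equation*}
\end{proof}

\subsection{Exact isomorphism}
Running the recursion until no mismatch remains would cost about $L\sqrt N$ queries, which is more than $n^2$ for graphs. We stop instead when about $L$ mismatches remain, since at that point we can afford to locate all of them.

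\begin{theorem}
\label{thm:main}
Let $G$ be any group of permutations of $N\geq2$ coordinates. There is a quantum algorithm that makes
\begin{equation*}
O\Bigl(\sqrt{N(1+\log|G|)}\,\log^{24}N\Bigr)
\end{equation*}
queries to $x,y\in\{0,1\}^\Omega$ and, except with negligible probability, returns an element $g\in G$ with $gy=x$ if there is one and rejects otherwise. The implied constant is absolute.
\end{theorem}

\begin{proof}
If $L\geq N$, read the input. Otherwise let $J$ be the largest integer with $d_J\geq L$, so that $L\leq d_J<FL$. The algorithm has four steps, and it rejects if one of them cannot be completed.
\begin{enumerate}
\item Form the comparison graph $\Gamma$ of $\Al_J$.
\item List the edges of $\Gamma$ cut by $z$, using Theorem~\ref{thm:search}(iii) with $k=2md_J$.
\item Choose any Boolean function $\hat z=(\hat x,\hat y)$ on $V$ that cuts exactly the listed edges. Then choose any admissible $g$ with $g\hat y=\hat x$.
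\item Search for a coordinate at which $gy$ and $x$ differ. Reject if one is found, and return $g$ otherwise.
\end{enumerate}
By Theorem~\ref{thm:align}, the first step makes at most $2m\cdot C\ell^{17}L\sqrt{N/d_J}=O(\ell^{24}\sqrt{NL})$ queries. The second makes $O(\ell^2\sqrt{2mN\cdot2mFL})=O(\ell^{16}\sqrt{NL})$, the third none, and the fourth $O(\ell^2\sqrt N)$.

If $x$ and $y$ are not isomorphic, then every $g$ has a mismatch, so the algorithm rejects except with negligible probability.

Suppose that $\pi y=x$. By Proposition~\ref{prop:comparison}, except with negligible probability, $\pi$ is admissible and the list in the second step is correct. A function $\hat z$ then exists, since $z$ is one. As $z$ and $\hat z$ cut the same edges of $\Gamma$, we have $\En_\Gamma(z\oplus\hat z)=0$. Every admissible $g$ therefore satisfies $\En_{\Delta_g}(z\oplus\hat z)=0$, which says that $g(y\oplus\hat y)=x\oplus\hat x$. Thus
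\begin{equation*}
gy=x\quad\Longleftrightarrow\quad g\hat y=\hat x\qquad\text{for every admissible }g .
\end{equation*}
It follows that $\pi$ is a valid choice in the third step, and that every valid choice is an isomorphism. The fourth step returns it.
\end{proof}

\begin{remark}
The algorithm need not learn either input. The function $\hat z$ may differ from $z$ on any union of components of $\Gamma$, and there can be as many as $N$ components. We have not tried to optimize the exponent $24$.
\end{remark}

\section{Examples}
\label{sec:examples}
The lower bounds in this section are routine applications of the following case of the adversary method \citep{ambainis02}. Let $\mathcal{X}$ and $\mathcal{Y}$ be nonempty sets of positive and negative inputs. If each member of $\mathcal{X}$ is at Hamming distance one from at least $p$ members of $\mathcal{Y}$, and each member of $\mathcal{Y}$ is at distance one from at least $p'$ members of $\mathcal{X}$, then at least a constant multiple of $\sqrt{pp'}$ quantum queries are required.

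\subsection{Graphs and hypergraphs}
\begin{corollary}
\label{cor:graphs}
For each fixed $k\geq2$ there are constants $c_k,c_k'>0$ such that, for all large $n$, the quantum query complexity of isomorphism of two unknown $k$-uniform hypergraphs on $n$ vertices lies between
\begin{equation*}
c_k\,n^{(k+1)/2}\qquad\text{and}\qquad c_k'\,n^{(k+1)/2}\log^{25}n .
\end{equation*}
In particular, the quantum query complexity of graph isomorphism is $n^{3/2}$ up to a polylogarithmic factor.
\end{corollary}

\begin{proof}
The upper bound is Theorem~\ref{thm:main} with $N=\binom nk$ and $|G|\leq n!$. For the lower bound, let $r=\lfloor n/(2k)\rfloor$ and fix $x$ to be a hypergraph consisting of $r$ disjoint edges. Let $\mathcal{X}$ and $\mathcal{Y}$ be the sets of inputs in which $y$ consists of $r$ and of $r+1$ disjoint edges, respectively. The former are positive and the latter negative. Adding or deleting one edge shows that we may take $p=\binom{\lceil n/2\rceil}{k}$ and $p'=r+1$.
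\end{proof}

For $k=2$, the lower bound is the known one mentioned in the introduction.

\subsection{Other groups}
If $\log|G|$ is polylogarithmic in $N$, then Theorem~\ref{thm:main} gives $\sqrt N(\log N)^{O(1)}$ queries. Order $\sqrt N$ is necessary for every $G$, as one sees by taking $x=0$. For example, equivalence of two unknown Boolean functions of $n$ variables has quantum query complexity $2^{n/2}n^{O(1)}$, whether the group consists of the translations, the permutations of the variables, or all invertible affine maps. For translations of a known function, see \citet{ckor}.

The dependence on $|G|$ cannot be improved in general, apart from logarithms. Divide $N=br$ coordinates into $r$ blocks of size $b$, and let $G$ be generated by the cyclic shifts of individual blocks and the permutations of the blocks. Then $\ln|G|\leq r\ln N$. The strings with exactly $\lfloor r/2\rfloor$ ones, all in different blocks, form a single orbit. Comparing them with the analogous strings with $\lfloor r/2\rfloor+1$ ones gives $p\geq N/2$ and $p'\geq r/2$, and hence a lower bound of order $\sqrt{Nr}$.

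\section{Extensions}
\label{sec:ext}
\subsection{Larger alphabets}
Suppose that $x$ and $y$ take values in a finite alphabet $\Sigma$, and that a query returns a whole symbol. Choose a uniformly random map from $\Sigma$ to $\{0,1\}^{\ell^2}$. Except with negligible probability, it is injective on the at most $2N$ symbols that occur. Applying it gives an equivalent Boolean instance on $\Omega\times\{1,\dots,\ell^2\}$, with $G$ acting on the first factor, and each bit query costs two symbol queries. Thus $\sqrt{NL}(\log N)^{O(1)}$ queries suffice for every $\Sigma$. This covers, among others, directed graphs with colored vertices and edges.

\begin{remark}
The tester of \citet{hlm} works for an arbitrary set of permutations, but Theorem~\ref{thm:main} does not extend to that setting. Take $x=y$ over a large alphabet, and let the set consist of all transpositions. Its size is polynomial in $N$, yet the problem is element distinctness, which requires order $N^{2/3}$ queries \citep{as}. In our proof, the group structure is used only for the symmetrization that gives \eqref{eq:law}.
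\end{remark}

\subsection{Automorphisms}
Let $\Al$ be the algorithm of Theorem~\ref{thm:main}, and symmetrize it, leaving rejections unchanged. If $h\in G$ and $hy=y$, then $\Al(x,\gamma y)\gamma h=\Al(x,\gamma hy)\gamma h$, so the law of the output is invariant under right multiplication by $h$. Conditionally on success, the output is therefore uniform on the set of all isomorphisms. Taking $x=y$ yields a uniformly random automorphism. If the automorphism group is nontrivial, such an element differs from the identity with probability at least $1/2$. Hence one can also decide with $O(n^{3/2}\log^{25}n)$ queries whether a graph has a nontrivial automorphism.

\subsection{Property testing}
Let $1/N\leq\epsilon\leq1$, and suppose that either $x$ and $y$ are isomorphic or $|gy-x|>\epsilon N$ for all $g\in G$. Run $\Al_j$ for the least $j$ with $d_j\leq\epsilon N/2$, and check its output by Theorem~\ref{thm:search}(ii) with $k=\epsilon N$. Since $d_j>\epsilon N/(2F)\geq1/N$, Theorem~\ref{thm:align} applies. Together with Theorem~\ref{thm:main}, this gives a tester with
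\begin{equation*}
O\Bigl(\min\bigl\{L/\sqrt\epsilon,\ \sqrt{NL}\bigr\}\log^{24}N\Bigr)
\end{equation*}
queries. This improves on the bound $O(L/\epsilon)$ of \citet{hlm} once $1/\epsilon$ exceeds a fixed power of $\log N$.

\section{Discussion}
\label{sec:discussion}
We have shown that, up to logarithmic factors, comparing two unknown graphs takes no more quantum queries than comparing an unknown graph with the hardest fixed one. The argument uses no structure theory of graphs or of permutation groups. It needs only the equality in law \eqref{eq:law}, which Lemma~\ref{lem:two} turns into a statement about all cuts at once.

We do not know whether the logarithmic factor in Corollary~\ref{cor:graphs} can be removed, as it can when one graph is fixed. Nor is Theorem~\ref{thm:main} tight for every individual group. If $G$ is generated by $N/2$ disjoint transpositions, then a single search over the pairs decides isomorphism with $O(\sqrt N)$ queries, although $\log|G|$ is of order $N$. It would be interesting to find a parameter of $G$ that determines the complexity. Finally, our results do not settle the promise problem for graphs with constant $\epsilon$, for which the bounds known to us are of order $n^{1/3}$ from below \citep{cfmw} and $n\log n$ from above \citep{hlm}.

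\appendix
\section{Proofs of the Lemmas}
Lemmas~\ref{lem:two} and~\ref{lem:short} both use an expander decomposition in which boundary edges contribute to the vertex weights. Decompositions of this kind appear in \citet{racke} and \citet{grst}; we include a proof to fix the constants. For disjoint vertex sets $S$ and $S'$, let $e(S,S')$ be the number of edges between them. Given vertex weights $w$ and sets $S\subseteq U\subseteq V$, put
\begin{equation*}
w_U(S)=w(S)+e(S,V\setminus U).
\end{equation*}

\begin{lemma}
\label{lem:exp}
Let $(V,E)$ be a multigraph, possibly with loops, with nonnegative integer vertex weights $w$ such that $w(V)+2|E|\leq8mN$. Let $0<\phi\leq1/(8\ell)$. There is a partition of $V$ with at most $4\phi\ell\,w(V)$ edges between different parts, such that every part $U$ satisfies
\begin{equation}
\label{eq:exp}
e(S,U\setminus S)\geq\phi\min\{w_U(S),\,w_U(U\setminus S)\}\qquad\text{for all }S\subseteq U.
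\end{equation}
\end{lemma}

\begin{proof}
Start with the single part $V$, and split a part along any set violating \eqref{eq:exp} for as long as one exists. Let $\theta(\alpha)=\alpha\log_2\alpha$, with $\theta(0)=0$, and consider the potential $\sum_U\theta(w_U(U))$. Each argument is an integer in $[0,8mN]$, and $\theta'\leq2\ell$ on $(0,8mN]$. The potential is thus nonnegative and is initially at most $2\ell\,w(V)$.

Consider a split in which the two sides have $w_U$-weights $\alpha\leq\alpha'$ and are joined by $k<\phi\alpha$ edges. It replaces $\theta(\alpha+\alpha')$ by $\theta(\alpha+k)+\theta(\alpha'+k)$ and leaves the other terms unchanged. Since $\theta(\alpha+\alpha')-\theta(\alpha)-\theta(\alpha')\geq\alpha$, the potential falls by at least
\begin{equation*}
\alpha-4\ell k\geq\alpha/2\geq k/(2\phi).
\end{equation*}
Summing over the splits bounds the number of edges between parts by $2\phi\cdot2\ell\,w(V)$.
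\end{proof}

\subsection{Proof of Lemma~\ref{lem:two}}
Put
\begin{equation*}
\eta=\frac1{4\ell},\qquad\phi=\frac1{32\ell^2},\qquad\delta^2=\frac1{512\ell^5},
\end{equation*}
so that $4\phi\ell=\eta/2$ and $\delta\sqrt{\ell/\phi}=\eta$.

Let $c$ be a permutation of $\Omega$ and let $u\in X\subseteq\Omega$. If $k\geq1$ is least with $c^ku\in X$, we put $c^Xu=c^ku$ and call $\{u,cu,\dots,c^{k-1}u\}$ the {\em excursion} of $u$ from $X$. The first-return map $c^X$ is a permutation of $X$, and the excursions of distinct points of $X$ are disjoint. The triangle inequality along each excursion therefore gives
\begin{equation}
\label{eq:return}
\sum_{u\in X}|t(c^Xu)-t(u)|\leq|ct-t|\qquad\text{for all }t\in\{0,1\}^\Omega .
\end{equation}

{\em The levels.} Let $X_1=\Omega$. Given a nonempty $X_j$, let $\Gamma_j$ be the multigraph on $X_j$ with an edge $\{u,c^{X_j}u\}$ for each $u\in X_j$ and each of the $2m$ sampled permutations $c$. We say that $u$ {\em owns} these $2m$ edges. Apply Lemma~\ref{lem:exp} to $\Gamma_j$ with $w\equiv m$, choosing the partition $\mathcal{P}_j$ by a fixed rule that depends only on the edge multiplicities. At most $\eta m|X_j|/2$ edges join different parts.

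Let $X_{j+1}$ be the set of points of $X_j$ that own more than $\eta m$ such edges. Then $|X_{j+1}|\leq|X_j|/2$, so at most $\ell$ of the sets $X_j$ are nonempty. The {\em level} of $u$ is the index $j\in\{1,\dots,\ell\}$ for which $u\in X_j\setminus X_{j+1}$.

{\em Symmetrization.} Define the operator $Z_j$ on $\mathbb{R}^{X_j}$ by
\begin{equation*}
(Z_jf)(u)=\frac1m\sum_{i=1}^m\Bigl(f\bigl(b_i^{X_j}u\bigr)-f\bigl(a_i^{X_j}u\bigr)\Bigr).
\end{equation*}
As in \citet{vc}, exchange $a_i$ and $b_i$ with probability $1/2$, independently for each $i$. This preserves the joint law of the sample and does not change any $X_j$ or $\mathcal{P}_j$. Conditionally on the sample before the exchanges, $Z_j$ is a sum of $m$ fixed matrices of norm at most $2/m$ with independent uniform signs. Theorem~\ref{thm:tropp}, with $\sigma^2=4/m$, gives
\begin{equation*}
\mathbb{P}\Bigl[\max_j\|Z_j\|\geq\delta\Bigr]\leq2\ell N\exp(-m\delta^2/8)=2\ell N\exp(-\ell^2/4096).
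\end{equation*}
From now on we assume that $\|Z_j\|\leq\delta$ for all $j$. The rest of the proof is deterministic. Fix $s,t\in\{0,1\}^\Omega$, and put
\begin{equation*}
D=\{u\colon s(u)\neq t(u)\},\qquad\rho=\frac1m\sum_{i=1}^m\bigl(|a_it-t|+|b_is-t|\bigr).
\end{equation*}
We must show that $|D|\leq4\ell^2\rho$. Let $D_j$ be the set of points of $D$ of level $j$. For $u\in D_j$, call the pair $(u,i)$ {\em bad} if $t(b_i^{X_j}u)\neq t(u)$, and let $B$ be the total number of bad pairs.

{\em Counting bad pairs.} We have $|b_it-t|\leq|b_is-t|+|D|$. Hence, by \eqref{eq:return}, the restriction of $t$ to $X_j$ cuts at most $m(\rho+|D|)$ edges of $\Gamma_j$. Let $t_j\in\{0,1\}^{X_j}$ take, on each part of $\mathcal{P}_j$, a majority value of $t$ on that part. Applying \eqref{eq:exp} in each part to the set where $t=1$, and using $w_U(S)\geq m|S|$, we obtain
\begin{equation*}
\sum_{u\in X_j}(t(u)-t_j(u))^2\leq\frac{\rho+|D|}{\phi}.
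\end{equation*}
If $u$ has level $j$, then $t_j(c^{X_j}u)=t_j(u)$ for all but at most $\eta m$ of the $2m$ permutations $c$, so $|(Z_jt_j)(u)|\leq\eta$. Writing $t=t_j+(t-t_j)$ on $X_j$ and using the Cauchy--Schwarz inequality,
\begin{equation}
\label{eq:Z}
\sum_{u\in D_j}|(Z_jt)(u)|\leq\eta|D_j|+\delta\sqrt{|D_j|(\rho+|D|)/\phi}.
\end{equation}
Because $t$ is Boolean, for fixed $u$ all nonzero differences $t(v)-t(u)$ are equal. Therefore
\begin{equation*}
\frac1m\#\bigl\{i\colon t(b_i^{X_j}u)\neq t(u)\bigr\}\leq\frac1m\#\bigl\{i\colon t(a_i^{X_j}u)\neq t(u)\bigr\}+|(Z_jt)(u)| .
\end{equation*}
By \eqref{eq:return}, the first term on the right sums to at most $\rho$ over $u\in D_j$. We now sum over all levels, using \eqref{eq:Z} and $\sum_j\sqrt{|D_j|}\leq\sqrt{\ell|D|}$, to get
\begin{equation}
\label{eq:bad}
\frac Bm\leq\ell\rho+\eta|D|+\delta\sqrt{\ell/\phi}\,(\rho+|D|)=(\ell+\eta)\rho+2\eta|D| .
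\end{equation}

{\em Descent along cycles.} Fix $i$. Call $v\in\Omega$ a {\em mismatch} if $s(v)\neq t(b_iv)$; there are $|b_is-t|$ mismatches. Call $u\in D$ {\em terminal} if $(u,i)$ is bad or if the excursion of $u$ from $D$ under $b_i$ contains a mismatch. Since excursions are disjoint, the number of terminal points is at most $B_i+|b_is-t|$, where $B_i$ counts the bad pairs with second entry $i$.

We claim that if $u\in D_j$ is not terminal, then $b_i^Du$ has level less than $j$. Write $u_p=b_i^pu$, and let $k\geq1$ be least with $u_k\in D$, so that $u_k=b_i^Du$. None of $u_0,\dots,u_{k-1}$ is a mismatch. As $u_0\in D$, we have $t(u_1)=s(u_0)=1-t(u)$. For $1\leq p<k$ we have $u_p\notin D$, and so $t(u_{p+1})=s(u_p)=t(u_p)$. Thus
\begin{equation*}
t(u_1)=t(u_2)=\dots=t(u_k)=1-t(u).
\end{equation*}
If any of $u_1,\dots,u_k$ belonged to $X_j$, the first such point would be $b_i^{X_j}u$, and $(u,i)$ would be bad. Hence $u_k\notin X_j$, which proves the claim.

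There are at most $\ell$ levels, so every point of $D$ reaches a terminal point after at most $\ell-1$ applications of $b_i^D$. Since $b_i^D$ is a bijection of $D$, it follows that $|D|\leq\ell\,(B_i+|b_is-t|)$. Averaging over $i$ and using \eqref{eq:bad},
\begin{equation*}
|D|\leq\ell\Bigl(\frac Bm+\rho\Bigr)\leq\ell(\ell+2)\rho+\frac{|D|}2 .
\end{equation*}
Therefore $|D|\leq2\ell(\ell+2)\rho\leq4\ell^2\rho$. \qed

\subsection{Proof of Lemma~\ref{lem:short}}
Let $E_0$ be the set of edges of $\Gamma$, with parallel edges regarded as distinct. Given a nonempty $E_i\subseteq E_0$, apply Lemma~\ref{lem:exp} to the whole graph $\Gamma$, with $w(v)=\deg_{E_i}(v)$ and $\phi=1/(16\ell)$. Call the resulting partition $\mathcal{P}_i$, and let $E_{i+1}$ consist of the edges of $\Gamma$ that join different parts. Then $|E_{i+1}|\leq4\phi\ell\cdot2|E_i|=|E_i|/2$. The process therefore ends with $E_h=\emptyset$ for some $h\leq2\ell$. The sets $E_i$ need not be nested.

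For $i<h$, put $\mu_i(v)=\deg_{E_i}(v)+\deg_{E_{i+1}}(v)$. On a part $U$ of $\mathcal{P}_i$, this is exactly the weight $w_U$ in \eqref{eq:exp}. Parts with $\mu_i(U)=0$ play no role and are omitted from the sums below. Define
\begin{equation*}
\omega(u,v)=\sum_{i<h}\ \sum_{U\in\mathcal{P}_i\colon u,v\in U}\frac{\mu_i(u)\mu_i(v)}{\mu_i(U)} .
\end{equation*}
For $f\in\mathbb{R}^V$, let $r_i(v)$ be $f(v)$ minus the $\mu_i$-weighted mean of $f$ on the part of $\mathcal{P}_i$ containing $v$. The usual formula for a variance in terms of pairwise differences gives
\begin{equation}
\label{eq:var}
\En_\omega(f)=\sum_{i<h}\sum_{v}\mu_i(v)\,r_i(v)^2 .
\end{equation}

For (a), note that $|\omega|\leq\sum_i\mu_i(V)/2=\sum_i(|E_i|+|E_{i+1}|)\leq3|E_0|\leq6mN$.

For (b), let $f$ be the indicator of $S$. By \eqref{eq:exp}, a part $U\in\mathcal{P}_i$ contributes
\begin{equation*}
\frac{\mu_i(U\cap S)\,\mu_i(U\setminus S)}{\mu_i(U)}\leq\min\{\mu_i(U\cap S),\mu_i(U\setminus S)\}\leq16\ell\,e(U\cap S,U\setminus S)
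\end{equation*}
to $\En_\omega(f)$. Summing over the parts and over the $h\leq2\ell$ values of $i$ gives (b).

For (c), we may delete the loops of $\Delta$. Consider a simple path $P$ in $\Gamma$ from $u$ to $v\neq u$, and put $P_0=P$. As long as $P_i$ contains an edge of $E_{i+1}$, let $P_{i+1}$ be the shortest subpath of $P_i$ containing all such edges. This stops at some $P_k$ with $k<h$. Let $u_i$ and $v_i$ be the first and last vertices of $P_i$.

The first and last edges of $P_i$ belong to $E_i$. For $i<k$, the portion of $P$ from $u_i$ to $u_{i+1}$ has no edge in $E_{i+1}$, so these two vertices lie in the same part of $\mathcal{P}_i$. The same holds for $v_i$ and $v_{i+1}$. Likewise, $u_k$ and $v_k$ lie in the same part of $\mathcal{P}_k$. All these parts have positive weight, and
\begin{equation*}
f(u)-f(v)=\sum_{i<k}\bigl(r_i(u_i)-r_i(u_{i+1})+r_i(v_{i+1})-r_i(v_i)\bigr)+r_k(u_k)-r_k(v_k).
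\end{equation*}
There are at most $4h$ terms, so the Cauchy--Schwarz inequality gives
\begin{equation}
\label{eq:path}
(f(u)-f(v))^2\leq4h\sum_{i<h}\Bigl(\sum_{e\in P\cap E_i}\sum_{p\in e}r_i(p)^2+\sum_{e\in P\cap E_{i+1}}\sum_{p\in e}r_i(p)^2\Bigr).
\end{equation}
Apply \eqref{eq:path} to the random paths of Theorem~\ref{thm:flow}, sum over the edges of $\Delta$, and take expectations. Each edge of $\Gamma$ is used at most $C\kappa\ell$ times in expectation. By \eqref{eq:var},
\begin{equation*}
\En_\Delta(f)\leq4h\cdot C\kappa\ell\sum_{i<h}\sum_p\mu_i(p)\,r_i(p)^2\leq8C\kappa\ell^2\,\En_\omega(f),
\end{equation*}
which is (c). \qed

\subsection{Proof of Lemma~\ref{lem:select}}
The derivative of the matrix logarithm at a positive definite matrix $S$ is the map
\begin{equation*}
\mathsf{D}_S(H)=\int_0^\infty(S+\lambda I)^{-1}H\,(S+\lambda I)^{-1}\,\mathrm{d}\lambda .
\end{equation*}
It preserves positive semidefiniteness and satisfies $\mathsf{D}_S(S)=I$. The logarithm is operator monotone and operator concave \citep[Chapter~V]{bhatia}. By concavity, whenever $S+H$ is also positive definite,
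\begin{equation}
\label{eq:tangent}
\ln(S+H)\preceq\ln S+\mathsf{D}_S(H).
\end{equation}

Let $R_g=(I+\Pi_g)/2$, which is positive definite. For $k\geq0$, define
\begin{equation*}
S_k=\sum_{g\in\mathcal{G}}R_g^{\otimes k},\qquad M_{k,g}=\mathsf{D}_{S_k}\bigl(R_g^{\otimes k}\bigr),\qquad\Phi_k=\bigl\langle\psi^{\otimes k},(\ln S_k)\,\psi^{\otimes k}\bigr\rangle,
\end{equation*}
where a zeroth tensor power is the scalar $1$. For each $k$, the operators $M_{k,g}$ are positive semidefinite and sum to the identity. They therefore form a measurement on $k$ copies, and it does not depend on $\psi$. Let $\varepsilon_k$ be the expectation of $\|\psi-\Pi_{\hat g}\psi\|^2$ when this measurement is applied to $\psi^{\otimes k}$.

We have $S_{k+1}=S_k\otimes I-\frac12\sum_gR_g^{\otimes k}\otimes(I-\Pi_g)$ and $\mathsf{D}_{S\otimes I}(H\otimes H')=\mathsf{D}_S(H)\otimes H'$. Hence \eqref{eq:tangent} gives
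\begin{equation*}
\ln S_{k+1}\preceq(\ln S_k)\otimes I-\frac12\sum_{g\in\mathcal{G}}M_{k,g}\otimes(I-\Pi_g).
\end{equation*}
Evaluating both sides on $\psi^{\otimes(k+1)}$ yields $\Phi_{k+1}\leq\Phi_k-\varepsilon_k/2$.

Now $\Phi_0=\ln|\mathcal{G}|$. If $\Pi_g\psi=\psi$, then $R_g^{\otimes T}$ fixes $\psi^{\otimes T}$. Since $S_T\succeq R_g^{\otimes T}$, operator monotonicity gives $\Phi_T\geq0$. Therefore $\sum_{k<T}\varepsilon_k\leq2\ln|\mathcal{G}|$. The required measurement chooses $k$ uniformly from $\{0,\dots,T-1\}$ and applies $\{M_{k,g}\}$ to the first $k$ copies. \qed

\end{document}
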